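# Nonlinear stability of four-dimensional spacetimes with supersymmetric compactifications

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $(K,k)$ be a compact Ricci-flat manifold that is linearly stable and has unobstructed deformations. We prove that $\mathbb R^{1+3}\times K$ is globally nonlinearly stable as a solution of the vacuum Einstein equations. The perturbations need not have any symmetry or compact support. The hypotheses hold whenever a cover of $K$ carries a parallel spinor, so the result covers tori and all Calabi–Yau, hyperkähler, $G_2$ and $\mathrm{Spin}(7)$ manifolds. This proves a conjecture of Andersson, Blue, Wyatt and Yau.

## 1. Introduction

Let $(K,k)$ be a compact connected Ricci-flat manifold of dimension $d$. The metric $\bar g=\eta+k$ on $\mathbb R^{1+n}\times K$ solves the vacuum Einstein equations. For $n=3$ and $K$ of special holonomy, these are the basic vacua of supergravity and string theory. Penrose [15] argued that they are classically unstable. The best previous results are the following.

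- Wyatt [16] proved stability for $n=3$ and $K$ a torus, under perturbations that do not depend on the point of $K$.
- Huneau and Stingo [6] proved global existence for a quasilinear model on $\mathbb R^{1+3}\times S^1$. Huneau, Stingo and Wyatt [7] then proved the stability of $\mathbb R^{1+3}\times S^1$ without symmetry.
- Andersson, Blue, Wyatt and Yau [3] proved stability when a cover of $K$ has a parallel spinor, provided that $n\ge9$ and the data are Schwarzschild outside a compact set. They conjectured stability for $n=3$ [3, Conjecture 1.2].

We prove this conjecture. To our knowledge it was open for every non-flat $K$.

Let $\Delta_L=\nabla^*\nabla-2\mathring R$ be the Lichnerowicz Laplacian of $k$ on symmetric 2-tensors. We assume:

**(S)** $\Delta_L\ge0$.

**(I)** The Ricci-flat metrics $k'$ near $k$ with $\operatorname{div}_kk'=0$ form a smooth manifold with tangent space $\ker\Delta_L$ at $k$.

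Both are elementary for flat $K$. If a cover of $K$ has a nonzero parallel spinor, (S) is [4, Theorem 1.1]. Condition (I) is then [2, Corollary 4 and its proof], which builds on [14]; that proof passes to a finite cover, so $K$ itself need not be spin.

Let $\mathsf e$ be the Euclidean metric and $r$ the radius on $\mathbb R^3$. Fix a smooth function $\chi$ equal to $0$ on $[0,\frac14]$ and to $1$ on $[\frac12,\infty)$.

**Theorem 1.** *Assume (S) and (I), and fix $0<\nu\le\frac14$. There are $N$, $C$ and $\epsilon_0>0$ with the following property. Consider smooth vacuum initial data on $\mathbb R^3\times K$ with metric and second fundamental form*
$$g_0=\mathsf e+k+\frac{\chi(r)}r(c\,\mathsf e+\mathfrak z)+p_0+p_0',\qquad \Theta=p_1+p_1'.$$
*Here $c$ is a constant, $\mathfrak z$ is a parallel tensor on $K$, the tensors $p_0,p_1$ are parallel along $K$, and $p_0',p_1'$ are arbitrary. Suppose that*
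$$|c|+|\mathfrak z|+\sum_{i=0,1}\Big(\sum_{|\alpha|\le5N}\sup\,\langle r\rangle^{1+\nu+i+|\alpha|}|\partial^\alpha p_i|+\|\langle r\rangle^{5N}p_i'\|_{C^{5N}}\Big)\le\epsilon\le\epsilon_0 .$$
*Then the maximal globally hyperbolic development is causally geodesically complete. Its future half is $\{t\ge1\}\times\mathbb R^3\times K$, and there*
$$|g-\bar g|\le\frac{C\epsilon}{(t+r)^{1-\nu/400}} .$$
*The metric induced on each copy of $K$ is within $C\epsilon(t+r)^{-3/2}$ of a Ricci-flat metric, which is itself within $C\epsilon(t+r)^{-1}$ of $k$.*

This class contains all small data that are Schwarzschild outside a compact set, as in [3]. Other examples are easy to produce. Take any small compactly supported perturbation of $\mathsf e+k$ and make it scalar-flat by a conformal change. Near infinity the solution of the conformal Laplace equation is a harmonic function on $\mathbb R^3$ plus an exponentially decaying term, so the result is admissible with $\Theta=0$.

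Theorem 2 below allows more general tails. For $K=S^1$ our class differs from that of [7]: we allow a $1/r$ tail in the radius of the circle, but require faster decay of the massive modes.

**Method.** Modes in the kernel of the Lichnerowicz Laplacian are waves, and the others are Klein–Gordon fields. If $K$ is curved, the waves force the massive modes, and the equations contain quadratic terms with no derivatives. The proof has two main new ingredients.

1. *A wave gauge whose reference connection follows the moduli of the solution.* It removes the undifferentiated interactions of the massless fields. It also keeps the mass operator self-adjoint as the moduli move.
2. *Recovery of decay from polynomial growth.* The energy estimate gives only a bound $\epsilon(t+r)^8$, but the exponent does not depend on the number of derivatives. A pointwise argument then gains a fixed power of decay at the cost of twenty derivatives, and we iterate it.

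We use Alinhac's ghost weight [1] and the weak null structure of Lindblad and Rodnianski [13]. We also use Klainerman's radial ODE for massive fields [10], as developed in [6, 12], and the improved decay of such fields near and outside the light cone [11]. Absorbing the mass into the gauge follows the idea of [5, 9]. Separating high-order estimates from decay is familiar from Nash–Moser arguments such as [5]. For the Einstein equations coupled to a single massive scalar field, see [8].

## 2. Moduli and gauge

Write $x=(t,\vec x)$ and $y\in K$. Indices $a,b,\dots$ refer to $\mathbb R^{1+3}$, indices $A,B,\dots$ to $K$, and Greek indices to both. They are moved with $\bar g$, except that a metric with upper indices is its inverse. The connection of $\bar g$ is $D=(\partial,\nabla)$, where $\partial$ acts in $x$ and $\nabla$ in $y$, and $\Box=\eta^{ab}\partial_a\partial_b$. We regard $h=g-\bar g$ as a function of $x$ with values in sections of $S^2(\mathbb R^{4*}\oplus T^*K)$.

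### 2.1. The family of vacua

Parametrize the manifold in (I) as $k_z=k+z+O(|z|^2)$, for small $z\in\ker\Delta_L$. Let $\nabla^z$ be the connection of $k_z$.

Let $\mathcal L_z$ act as the scalar, Hodge and Lichnerowicz Laplacian of $k_z$ on the $ab$, $aB$ and $AB$ components respectively. It is self-adjoint for the $L^2(K)$ product $\langle\cdot,\cdot\rangle_z$ defined by $k_z$ and the Euclidean metric of $\mathbb R^4$. Let $\Pi_z$ be its spectral projection onto the eigenvalues near $0$. This is a smoothing operator of finite rank, smooth in $z$. Put $\mathcal L=\mathcal L_0$, $\Pi=\Pi_0$ and $\mathcal N=\ker\mathcal L$.

**Lemma 2.1.** *For small $z$:*

(a) *$\Pi_z\mathrm{Lie}_Wk_z=0$ for every vector field $W$ on $K$.*

(b) *$\mathcal L_z\Pi_z=0$, and $\mathcal L_z+\Pi_z$ is uniformly positive.*

(c) *$\Pi_z\nabla^z_X=0$ for every $k_z$-parallel vector field $X$.*

*Proof.* By the theorems of Hodge and Bochner, the small eigenvalues on functions and 1-forms are zero, and their eigenspaces consist of parallel tensors. The map $W\mapsto\mathrm{Lie}_Wk_z$ intertwines the Hodge and Lichnerowicz Laplacians and kills parallel fields. This gives (a).

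Let $\dot k$ be a derivative of $k_z$ with respect to $z$. Linearizing $\mathrm{Ric}=0$ gives
$$\mathcal L_z\dot k=-\mathrm{Lie}_{W(\dot k)}k_z,\qquad W(\dot k)=\big(\operatorname{div}\dot k-\tfrac12d\operatorname{tr}\dot k\big)^\sharp, \tag{2.1}$$
with all operations taken for $k_z$. By (a), $\mathcal L_z\Pi_z\dot k=0$. The tensors $\Pi_z\dot k$ span the $AB$ part of the range of $\Pi_z$, because they do so at $z=0$. With (S), this gives (b).

Extend $X$ to a smooth family of parallel fields and differentiate $\mathrm{Lie}_Xk_z=0$. We get $\nabla^z_X\dot k=-\mathrm{Lie}_{\dot X}k_z$. Since $\nabla^z_X=\mathrm{Lie}_X$ commutes with $\Pi_z$, part (a) shows that it kills $\Pi_z\dot k$. It also kills parallel tensors, which gives (c). ∎

In particular, elements of $\ker\Delta_L$ are divergence free. Their traces are harmonic, hence constant.

An element $\phi\in\mathcal N$ consists of a constant matrix $\phi_{ab}$, parallel 1-forms $\phi_{aB}dy^B$, and $z\in\ker\Delta_L$. Put $\zeta=(\phi_{aB},z)$. Let $\theta^a$ be the $k_z$-parallel form cohomologous to $\phi^a{}_Bdy^B$, and define
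$$\hat g_\phi=(\eta+\phi)_{ab}(dx^a+\theta^a)(dx^b+\theta^b)+k_z=\bar g+\Phi(\phi),\qquad \Phi(\phi)=\phi+O(|\phi|^2).$$
For constant $\phi$, this metric is parallel for the connection of $\eta+k_z$. It therefore has that connection and is Ricci-flat. Its inverse has $\hat g^{AB}=k_z^{AB}$, the fields $X^a=\hat g^{aB}\partial_B$ are $k_z$-parallel, and $\hat g^{ab}$ is constant on $K$.

By the implicit function theorem, applied at each $x$, every $g$ near $\bar g$ has a unique decomposition
$$g=\hat g_{\phi(x)}+\psi,\qquad \Pi_{z(x)}\psi(x)=0,$$
with $\phi(x)$ a smooth function of $h(x)\in L^2(K)$. Since $\Pi\psi=(\Pi-\Pi_z)\psi$,
$$\phi-\Pi h\ \text{ and }\ \psi-(1-\Pi)h\ \text{ are bilinear in $\phi$ and $(\phi,\psi)$, with coefficients smooth in $\phi$.} \tag{2.2}$$

### 2.2. The gauge

On $\{t\ge1\}$ put
$$u=t-r,\qquad q=\langle u\rangle,\qquad q_-=\langle\min(u,0)\rangle,\qquad \tau=t+r/2.$$
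Note that $q\lesssim\tau$.

Call $\mathfrak m\in\mathcal N$ a *tail* if $\mathfrak m_{i\beta}=\frac12\bar g_{i\beta}\operatorname{tr}\mathfrak m$ for $i=1,2,3$. This says that $\mathfrak m/r$ satisfies the linearized wave gauge condition. Given a tail with $|\mathfrak m|\le\epsilon$, set
$$\xi=\tfrac12\big(\mathfrak m_{00}+\tfrac12\operatorname{tr}\mathfrak m\big)\chi(r/t)\chi(t/r)\log t\;\partial_t,\qquad F=\Box\xi,\qquad \phi^0=\chi(r/t)\frac{\mathfrak m}r+\mathrm{Lie}_\xi\eta .$$
Then
$$|\partial^\alpha\phi^0|+\tau|\partial^\alpha F|\lesssim\epsilon\tau^{-1-|\alpha|}\log(2\tau),$$
with no logarithm for the $\zeta$ components of $\phi^0$. For $t/2\le r\le2t$,
$$\phi^0_{ab}x^ax^b=\frac{\mathfrak m_{00}t^2+\frac12(\operatorname{tr}\mathfrak m)r^2}r-\big(\mathfrak m_{00}+\tfrac12\operatorname{tr}\mathfrak m\big)t. \tag{2.3}$$
This function is homogeneous and vanishes on $r=t$, which is the purpose of $\xi$.

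Let $\mathsf C$ denote Christoffel symbols. Our gauge vector is
$$V^\mu=g^{\alpha\beta}\big(\mathsf C^\mu_{\alpha\beta}[g]-\mathsf C^\mu_{\alpha\beta}[\eta+k_z]\big)-F^\mu .$$
The second symbol is computed for constant $z$ and then evaluated at $z=z(x)$. We solve
$$-2\,\mathrm{Ric}[g]+\mathrm{Lie}_Vg=0 . \tag{2.4}$$

This system has principal part $g^{\alpha\beta}D_\alpha D_\beta h$. The terms involving $z(h)$ are of first order, local in $x$, and smooth on Sobolev spaces over $K$. The usual energy proofs of local existence, Cauchy stability and continuation therefore apply on $\mathcal D_T\times K$, where
$$\mathcal D_T=\{t\ge1,\ \tau\le T\}$$
is a compact cone with uniformly spacelike boundary.

Given vacuum data, a lapse and a shift, choose $\partial_tg_{0\mu}$ so that $V=0$ at $t=1$. As usual, the constraints give $\partial_tV=0$ there, and the Bianchi identity gives a homogeneous wave equation for $V$. Thus $V=0$ and $g$ is Ricci-flat.

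**Theorem 2.** *Assume (S) and (I), and fix $0<\nu\le\frac14$. Let $N$ be a sufficiently large even integer, and then let $\epsilon$ be sufficiently small. Suppose that $\mathfrak m$ is a tail with $|\mathfrak m|\le\epsilon$, and that the local solution just described satisfies*
$$\big\|\partial^\alpha\big(h-\chi(r)\mathfrak m/r\big)\big\|_{C^N(K)}\le\epsilon\langle r\rangle^{-1-\nu-|\alpha|}\qquad\text{at }t=1,\quad|\alpha|\le2N, \tag{2.5}$$
*where $\partial^\alpha$ includes time derivatives. Then $g$ exists for all $t\ge1$ and is future causally geodesically complete. It obeys the bounds (B1)–(B5) of Section 4 at order $N/2$ with $Y=C\epsilon$, also pointwise on $K$.*

## 3. Structure of the equations

Let $Z$ range over the Lorentz fields $Z_{ab}=x_a\partial_b-x_b\partial_a$. Vector fields on $\mathbb R^{1+3}$ act on tensors componentwise. Put
$$|x|=(t^2+r^2)^{1/2},\qquad\ell_a=\frac{x_a}{|x|},\qquad\ell_A=0,\qquad\mathsf n=\sum_a\ell_a\partial_a,\qquad\lambda=\ell^a\ell_a=\frac{r^2-t^2}{|x|^2}.$$
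Then $\ell(\mathsf n)=1$. The projection $\pi p=p-p(\mathsf n,\mathsf n)\,\ell\otimes\ell$ kills $\ell\otimes\ell$ and changes only the $ab$ components of $p$.

The *good derivatives* $\bar\partial$ are $|x|^{-1}Z$, $\lambda\partial$ and $|x|^{-1}\partial$. We use the following lists of quantities:
$$\mathbf h=(\phi,\psi),\qquad\mathbf a=(\partial\phi,\psi,D\psi),\qquad\mathbf b=(\mathbf a,\partial^2\phi,D^2\psi),$$
$$\mathbf G=(\bar\partial\mathbf h,\ \psi,\ \nabla\psi,\ \mathbf h\cdot\partial\mathbf h,\ F),\qquad\mathbf s=(\zeta,\ \pi\partial\phi,\ \partial\psi,\ \mathbf G).$$
The entries of $\mathbf G$ will gain from the ghost weight. The entries of $\mathbf s$ will decay at least like $\tau^{-1}$, with no loss.

We write $\mathcal O(f\cdot f')$ for a finite sum of expressions bilinear in the entries of $f$ and $f'$, and similarly $\mathcal O(f)$ for linear expressions. The coefficients are smooth in $(y,\phi,\mathbf a)$ and are symbols of order $0$ in $x$. The expressions may be composed with smoothing operators on $K$ that depend smoothly on $\phi$. For example,
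$$\partial_a=\ell_a\mathsf n-|x|^{-1}\mathsf n^bZ_{ab},\qquad\partial_a\partial_bf=\ell_a\ell_b\,\mathsf n^c\mathsf n^e\partial_c\partial_ef+\mathcal O(|x|^{-1}Z\partial f). \tag{3.1}$$

Set $H=g^{-1}-\bar g^{-1}$, $\hat H^{ab}=\hat g^{ab}-\eta^{ab}$ and $H_{\ell\ell}=H^{ab}\ell_a\ell_b$. Observe that
$$H^{\alpha B},\ h_{\alpha B}=\mathcal O(\zeta,\psi),\qquad\nabla h=\mathcal O(\zeta,\nabla\psi). \tag{3.2}$$
Define the operators
$$P=g^{\alpha\beta}D_\alpha D_\beta+2\mathring R,\qquad\hat\Box=\hat g^{ab}\partial_a\partial_b,\qquad\mathcal K_\phi=\hat\Box+2\nabla^z_{X^a}\partial_a-\mathcal L_z-\Pi_z .$$
Finally, let $\mathcal P(p)=\frac14(\operatorname{tr}p)^2-\frac12\operatorname{tr}(p^2)$, and let $\bar{\mathcal P}$ be its average over $K$.

**Lemma 3.1.** *A small solution of (2.4) with $V=0$ satisfies*
$$P\,\partial h=\partial\,\mathrm{Lie}_F\eta+\mathcal O\big(\mathbf s\cdot\mathbf b+\mathbf a\cdot(\mathbf a,\partial\mathbf G)+(\phi,\mathbf b)\cdot(\partial F,\partial^2F)\big), \tag{E1}$$
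$$\hat\Box\phi=\mathrm{Lie}_F\eta+\ell\otimes\ell\,\bar{\mathcal P}(\pi\mathsf n\phi)+\mathcal O\big((\mathbf G,\partial\psi)\cdot\mathbf b+\mathbf h\cdot\partial F\big), \tag{E2}$$
$$\mathcal K_\phi\psi=\mathcal O\big(\zeta\cdot\partial\phi+(\mathbf a,F)\cdot\mathbf b+\mathbf h\cdot\partial F\big), \tag{E3}$$
$$\ell_a\ell_b\,\partial H^{ab}=\mathcal O(\mathbf G),\qquad\ell_a\ell_b\,\partial\hat H^{ab}=\mathcal O(\mathbf G), \tag{E4}$$
$$\partial^a\phi_{ab}-\tfrac12\partial_b\operatorname{tr}\phi-F_b=\mathcal O(\mathbf h\cdot\mathbf a). \tag{E5}$$

*Proof.* **The gauge condition.** The vector $V+F$ is affine in $(\partial\phi,D\psi)$. It vanishes when $\mathbf a=0$, because every $\hat g_\phi$ has the reference connection. Hence
$$D^\alpha(\phi+\psi)_{\alpha\beta}-\tfrac12D_\beta\operatorname{tr}(\phi+\psi)-F_\beta=\mathcal O(\mathbf h\cdot\mathbf a).$$
Take $\beta=b$, average over $K$, and use $\Pi\psi=(\Pi-\Pi_z)\psi$. This gives (E5).

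Put $p=\mathsf nh$. The same equation and (3.1) give
$$\partial_ah=\ell_ap+\mathcal O(\mathbf G),\qquad p\ell=\tfrac12(\operatorname{tr}p)\ell+\mathcal O(\mathbf G),\qquad\lambda p=\mathcal O(\mathbf G). \tag{3.3}$$
So $p(\ell,\ell)=\mathcal O(\mathbf G)$, which is the first part of (E4). Its average over $K$ gives the second part.

**The full equation.** By the Ricci–DeTurck formula (see [3, §2]), equation (2.4) reads
$$g^{\alpha\beta}D_\alpha D_\beta h+\mathcal C(g)-Q_g(Dh,Dh)-\mathrm{Lie}_\Upsilon g=\mathrm{Lie}_Fg, \tag{3.4}$$
where $\Upsilon=g^{AB}(\mathsf C_{AB}[k_z]-\mathsf C_{AB}[k])$.

The term $\mathcal C(g)$ is a contraction of the curvature of $k$ with $g^{AB}$ and $g_{\alpha B}$. By (3.2), it equals $2\mathring Rh$ plus terms quadratic in $(\zeta,\psi)$. Since $z$ is divergence free with constant trace, $\Upsilon=\mathcal O(z\cdot(\zeta,\psi))$. The quadratic form $Q$ satisfies
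$$Q_{\bar g}(\ell\otimes p,\ell\otimes p)=\ell\otimes p^2\ell+p^2\ell\otimes\ell-p\ell\otimes p\ell+\lambda p^2-\tfrac12\operatorname{tr}(p^2)\,\ell\otimes\ell .$$
Inserting (3.3), and using it again to replace $\mathcal P(p)$ by $\mathcal P(\pi p)$, we get
$$Q_{\bar g}(\partial h,\partial h)=\ell\otimes\ell\,\mathcal P(\pi p)+\mathcal O(\mathbf G\cdot\mathbf a). \tag{3.5}$$
It follows that
$$Ph=\mathrm{Lie}_F\eta+\ell\otimes\ell\,\mathcal P(\pi p)+\mathcal S_0(\phi)+\mathcal O\big((\zeta,\mathbf G)\cdot\mathbf a+\mathbf h\cdot\partial F\big),$$
where $\mathcal S_0$ vanishes to second order at $\zeta=0$.

Apply $\partial$. Since $\pi p=\mathcal O(\mathbf s)$, the right side takes the form in (E1). So does the commutator, because (3.1), (3.2) and (E4) give
$$\partial H^{ab}\,\partial_a\partial_bh=\mathcal O\big(\mathbf G\cdot\mathbf b+\mathbf a\cdot(\mathbf a,\partial\mathbf G)\big),\qquad\partial H^{\alpha B}D_\alpha\nabla_Bh=\mathcal O(\mathbf s\cdot\mathbf b+\mathbf a\cdot\zeta).$$

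**Separating the modes.** Treat $\phi$ and $\psi$ as independent fields, and expand the left side of (3.4) in powers of $\mathbf b$ at a fixed value of $\phi$. The constant term vanishes. The linear term is the linearization at the exact solution $\hat g=\hat g_\phi$ in the direction $\dot g=\Phi'(\phi)\dot\phi+\psi$, evaluated at a point where $\dot\phi=0$. This linearization is
$$\hat\Box\dot g+2\nabla^z_{X^a}\partial_a\dot g-\mathcal L_z\dot g-\mathrm{Lie}_{W(\dot k)}\hat g .$$
The first three terms form the Lichnerowicz wave operator of $\hat g$; here we use that parallel fields annihilate the curvature. The last term comes from varying the reference connection.

The terms of degree at least two in $\mathbf b$ are
$$-Q_{\bar g}(\partial h,\partial h)+\eta^{ab}\Phi''(0)(\partial_a\phi,\partial_b\phi)+\mathcal O(\mathbf G\cdot\mathbf b).$$
The middle one is $\mathcal O(\mathbf G\cdot\mathbf a)$ by (3.1). With (3.5) we obtain
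$$\Phi'(\phi)\hat\Box\phi+\mathcal K_\phi\psi+\Lambda=\mathrm{Lie}_F\eta+\ell\otimes\ell\,\mathcal P(\pi p)+\mathcal O(\mathbf G\cdot\mathbf b+\mathbf h\cdot\partial F), \tag{3.6}$$
where
$$\Lambda=2\nabla^z_{X^a}\Phi'(\phi)\partial_a\phi-2\,dx^a\odot\hat g\big(W(\partial_ak_z),\cdot\big)=\mathcal O(\zeta\cdot\partial\phi).$$

The key cancellation is $\Pi_z\Lambda=0$. For the first term of $\Lambda$ this is Lemma 2.1(c). The second term has no $AB$ components, and $W$ is orthogonal to parallel forms because it is a divergence.

Also $\Pi_z\mathcal K_\phi\psi=-[\hat\Box,\Pi_z]\psi=\mathcal O((\psi,\partial\psi)\cdot\mathbf b)$, by Lemma 2.1. Now apply $(\Pi_z\Phi'(\phi))^{-1}\Pi_z=\Pi+O(\phi)$ to (3.6). This gives (E2). Substituting (E2) back into (3.6) gives (E3). ∎

We record a cruder form of (E3):
$$(\Box-\mathcal L-\Pi)\psi=\mathcal O\big((\phi,\mathbf a,F)\cdot\mathbf b+\mathbf h\cdot\partial F\big). \tag{3.7}$$

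## 4. The bootstrap

Put $\delta=\nu/100$ and $\kappa=\delta/4$, and fix an integer $m>d/2$. Put $N_0=N/2+10$, and take $N$ so large that
$$N-3-20\lceil11/\delta\rceil\ge N_0+m+2. \tag{4.1}$$

Let $\Gamma^I$ be a word in the fields $\partial$ and $Z$. Its order $|I|$ counts each $\partial$ once and **each $Z$ twice**. Let $[I]$ be the number of $Z$'s in it. Write $\|\cdot\|$ for the $L^2(K)$ norm, and define functions of $x$ by
$$|f|_{j,l}=\sum_{|I|\le j}\tau^{-\kappa[I]}\|\Gamma^If(x)\|_{H^l(K)},\qquad|f|_j=|f|_{j,0},\qquad|f|_{\rm lo}=|f|_{N/2+5,\,m}.$$
We have $[\Gamma,\partial]=\mathcal O(\partial)$ and $[\Gamma,\bar\partial]=\mathcal O(\bar\partial)$. So in $|\partial f|_j$ and $|\bar\partial f|_j$ we may put the derivative on either side of $\Gamma^I$. Also
$$|Zf|_j\lesssim\tau^\kappa|f|_{j+2},\qquad|\bar\partial f|_j\lesssim\tau^{-1+\kappa}|f|_{j+2}+q\tau^{-1}|\partial f|_j .$$

For a positive function $Y$, let $\mathrm B_j(Y)$ denote the following bounds on $\mathcal D_T$:
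$$\|\Gamma^I\phi\|\le Y\tau^{-1+\kappa\max([I],1)}\quad(|I|\le j),\qquad|\zeta|_j\le Y\tau^{-1}, \tag{B1}$$
$$q|\partial\phi|_j+q^2|\partial^2\phi|_j\le Y\tau^{-1+\delta}, \tag{B2}$$
$$|D^{\le2}\psi|_j\le Y\tau^{-3/2}, \tag{B3}$$
$$|\pi\partial\phi|_j\le Y\tau^{-1}q^{-3/4}, \tag{B4}$$
$$|\hat H_{\ell\ell}|_j\le Y\tau^{-1-\nu/2}q^{1/2}. \tag{B5}$$

**Bootstrap assumption.** The solution is smooth on $\mathcal D_T\times K$ for some $T\ge2$, and $\mathrm B_{N_0}(\epsilon_1)$ holds, with (B3) in the stronger norm $|\cdot|_{N_0,m}$.

Here $\epsilon\le\epsilon_1$, and $\epsilon_1$ is small depending on $K$, $k$, $\nu$ and $N$. Implicit constants never depend on $T$, $\epsilon$ or $\epsilon_1$. The assumption gives
$$\begin{aligned}|\mathbf h|_{\rm lo}&\lesssim\epsilon_1\tau^{-1+\kappa},&|\mathbf s|_{\rm lo}&\lesssim\epsilon_1\tau^{-1},\\|\mathbf b|_{\rm lo}&\lesssim\epsilon_1(\tau q)^{-3/4},&|(\partial^{\le1}\mathbf G,D^{\le2}\psi)|_{\rm lo}&\lesssim\epsilon_1\tau^{-3/2}.\end{aligned} \tag{4.2}$$

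When a word of order at most $N$ is distributed over a product, all factors but one receive order at most $N/2$. Moreover $H^m(K)$ multiplies $H^l(K)$ for $l\le m$. So for $j\le N$ and $l\le m$,
$$|\mathcal O(f\cdot f')|_{j,l}\lesssim|f|_{j,l}|f'|_{\rm lo}+|f|_{\rm lo}|f'|_{j,l}+|f|_{\rm lo}|f'|_{\rm lo}|(\phi,\mathbf a)|_{j,l}. \tag{4.3}$$

Under (2.5) and the bootstrap assumption we prove two propositions.

**Proposition A.** *$\mathrm B_{N-3}(C\epsilon\tau^{11})$ holds.*

**Proposition B.** *Let $Y=C_0\epsilon\tau^\sigma$, with $C_0\ge1$ and $0\le\sigma\le11$, and let $j+20\le N-3$. Then $\mathrm B_{j+20}(Y\tau^\delta)$ implies $\mathrm B_j(CY)$.*

## 5. Proof of Proposition A

### 5.1. Weighted estimates

Put
$$w=\tau^{-5}e^{-2\operatorname{arsinh}u},\qquad\|f\|_*=\|wf\|_{L^2(\mathcal D_T)}.$$
Then $\tau^{-7}\lesssim w\lesssim\tau^{-3}$. Consider weights $\omega=w^2\tau^{-\rho}q^{\rho'}$ with $-1\le\rho\le N$ and $|\rho'|\le2$. As functions of $(\tau,u)$, they satisfy $-\partial_\tau\omega\approx\omega/\tau$ and $-\partial_u\omega\approx\omega/q$.

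Integrating $\partial_t(\omega|f|^2)$ gives the Hardy inequality
$$\int_{\mathcal D_T}\omega q^{-1}|f|^2\lesssim\int_{t=1}\omega|f|^2+\int_{\mathcal D_T}\omega q\,|\partial_tf|^2 . \tag{5.1}$$

**Lemma 5.1.** *Let $\mathcal I=\tau^{-1}\|\partial U\|^2+q^{-1}\big(\|\bar\partial U\|^2+\langle\mathcal LU,U\rangle_0\big)$. Then*
$$\int_{\mathcal D_T}\omega\,\mathcal I\lesssim\int_{t=1}\omega\|D^{\le1}U\|^2+\int_{\mathcal D_T}\omega\big(\tau\|PU\|^2+\epsilon_1\tau^{-1}\|U\|^2\big).$$
*For $\mathcal N$-valued $U$, the same holds with $\hat\Box$ in place of $P$ and without the last term.*

*Proof.* Use the positive definite fibre metric, and define
$$J^a=-\int_K\Big[g^{a\beta}\langle D_\beta U,\partial_tU\rangle-\tfrac12\delta^a_0\big(g^{\alpha\beta}\langle D_\alpha U,D_\beta U\rangle-2\langle\mathring RU,U\rangle\big)\Big].$$
Then
$$-\partial_aJ^a=\int_K\Big[\langle PU,\partial_tU\rangle+D_\alpha H^{\alpha\beta}\langle D_\beta U,\partial_tU\rangle-\tfrac12\partial_tH^{\alpha\beta}\langle D_\alpha U,D_\beta U\rangle\Big].$$
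For $H=0$ we have $J^a\partial_a\tau\approx\|\partial U\|^2+\langle\mathcal LU,U\rangle_0$ and
$$2J^a\partial_au=\|(\partial_t+\partial_r)U\|^2+r^{-2}\|\nabla_{S^2}U\|^2+\langle\mathcal LU,U\rangle_0 .$$
So in that case $-J^a\partial_a\omega\gtrsim\omega\mathcal I$.

By (3.2), (E4), (B5) and (4.2),
$$|D^{\le1}H^{\alpha B}|+|\ell_a\ell_b\partial H^{ab}|+|\bar\partial H|+q^{-1}|H_{\ell\ell}|\lesssim\epsilon_1\tau^{-1},$$
$$|\partial H|+q^{-1}|H|\lesssim\epsilon_1(\tau q)^{-1/2}.$$
Apply (3.1) to the derivatives of $U$, $H$ and $u$, noting that $|Zu|\lesssim q$. The terms containing $H$ in $\omega^{-1}\partial_a(\omega J^a)$ are then bounded by a constant times
$$\epsilon_1\tau^{-1}\|DU\|^2+\epsilon_1(\tau q)^{-1/2}\|\partial U\|\,\|\bar\partial U\|\lesssim\epsilon_1\big(\mathcal I+\tau^{-1}\|U\|^2\big).$$

Add $C\epsilon_1\tau^{-1}\|U\|^2$ to $J^0$. This makes the flux through $\tau=T$ nonnegative, and creates only favourable terms and an error of the same size. Integrate over $\mathcal D_T$ and use Cauchy–Schwarz on the term with $PU$. The proof for $\hat\Box$ is the same with the $K$ directions omitted. ∎

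### 5.2. The commuted equations

Define
$$\mathcal B=\tau^{-1}|\mathbf b|_N+(\tau q)^{-1/2}|\partial^{\le1}\mathbf G|_N+(\tau q)^{-3/4}\big(|\phi|_N+q|\partial\phi|_N\big),\qquad E=\|\tau^{1/2}\mathcal B\|_* .$$
Note that
$$(\tau q)^{-3/4}|(\phi,\mathbf a,\mathbf s,\partial\mathbf G)|_N\lesssim\mathcal B. \tag{5.2}$$
By (4.2) and (4.3),
$$\big|\mathcal O\big((\phi,\mathbf a,F)\cdot\mathbf b+\mathbf h\cdot\partial F\big)\big|_N\lesssim\epsilon_1\tau^{1/2}\mathcal B+\epsilon\tau^{-2}. \tag{5.3}$$
We claim that for $|I|\le N$,
$$\tau^{-\kappa[I]}\|P\Gamma^I\partial h\|\lesssim\epsilon\tau^{-2}+\epsilon_1\mathcal B, \tag{5.4}$$
$$(\tau q)^{1/4}\tau^{-\kappa[I]}\|\hat\Box\Gamma^I\phi\|\lesssim\epsilon\tau^{-2}+\epsilon_1\mathcal B+\epsilon_1\tau^{-1/2}q^{-3/2}|\hat H_{\ell\ell}|_N. \tag{5.5}$$

*The sources.* The right side of (E1) obeys the bound in (5.4), by (4.2), (4.3) and (5.2). The quadratic terms in (E2) are bounded in $|\cdot|_N$ by a constant times
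$$\epsilon_1\Big(\tau^{-1}|\partial\phi|_N+\tau^{-3/2}|\mathbf b|_N+(\tau q)^{-3/4}|\partial^{\le1}\mathbf G|_N+\tau^{-2}|\phi|_N\Big)+\epsilon\tau^{-3}.$$
After multiplication by $(\tau q)^{1/4}$, this obeys the bound in (5.5). So does $\mathrm{Lie}_F\eta$.

*The commutators.* The commutator $[\Gamma^I,P]$ is a sum of terms $(\mathrm{Lie}_JH)^{\alpha\beta}D_\alpha D_\beta\Gamma^{J'}$. Here $I$ splits into subwords $J\ne\emptyset$ and $J'$, and $\mathrm{Lie}_J$ is the iterated Lie derivative. The same holds for $\hat\Box$ with $\hat H$. In the bounds below we include the factor $\tau^{-\kappa[I]}$. There are three cases.

1. Suppose $|J|\le N/2$, and either $[J]\ge1$ or one of the indices $\alpha,\beta$ is internal. By (B1) and (3.2), the coefficient is $O(\epsilon_1\tau^{-1+\kappa[J]})$. The two commutators contribute $\epsilon_1\tau^{-1}|D^2\partial h|_{N-1}$ and $\epsilon_1\tau^{-1}|\partial\phi|_N$.

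2. Suppose $|J|\le N/2$, $[J]=0$, and both indices are flat. The coefficient is $O(\epsilon_1(\tau q)^{-3/4})$, and its $\ell\ell$ component is $O(\epsilon_1\tau^{-1})$ by (E4). By (3.1) we get the terms of case 1, together with $\epsilon_1(\tau q)^{-3/4}|\bar\partial\partial h|_N$ and $\epsilon_1(\tau q)^{-3/4}|\bar\partial\phi|_N$ respectively.

3. Suppose $|J|>N/2$. For $P$ we get $|\mathbf h|_N|\mathbf b|_{\rm lo}\lesssim\epsilon_1\mathcal B$. For $\hat\Box$, the covector $x_a$ is Lorentz invariant, so
$$\tau^{-\kappa[J]}|(\mathrm{Lie}_J\hat H)_{\ell\ell}|\lesssim|\hat H_{\ell\ell}|_N+\tau^{-1}|\phi|_N .$$
With (3.1) and (B2), the contribution is
$$\epsilon_1\tau^{-1+\delta}q^{-2}|\hat H_{\ell\ell}|_N+\epsilon_1\tau^{-2+2\delta}q^{-1}|\phi|_N .$$

Each of these terms is allowed in (5.4) or (5.5), as appropriate. This proves the claim.

### 5.3. Closing the estimate

By (2.5), all the initial terms below are $O(\epsilon)$. The Hardy inequality and (E4) give
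$$\big\|q^{-3/2}|\hat H_{\ell\ell}|_N\big\|_*\lesssim\epsilon+\big\|q^{-1/2}|\partial\hat H_{\ell\ell}|_N\big\|_*\lesssim\epsilon+E .$$
Apply Lemma 5.1 to $\Gamma^I\phi$ with $\omega=w^2(\tau q)^{1/2}\tau^{-2\kappa[I]}$, and then use (5.1). We get
$$\big\|\tau^{-1/4}q^{-3/4}\big(|\phi|_N+q|\partial\phi|_N\big)\big\|_*+\big\|q^{-1/2}|\bar\partial\phi|_N\big\|_*\lesssim\epsilon+\epsilon_1E .$$
Next apply Lemma 5.1 to $\Gamma^I\partial h$ with $\omega=w^2\tau^{-2\kappa[I]}$. By (S), $\langle\mathcal LU,U\rangle_0\approx\|(1-\Pi)U\|_{H^1}^2$. Passing from $h$ to $(\phi,\psi)$ by (2.2) and (5.3), we get
$$\big\|\tau^{-1/2}|\partial^2\mathbf h|_N\big\|_*+\big\|q^{-1/2}\big(|\bar\partial\partial\mathbf h|_N+|\partial\psi|_{N,1}\big)\big\|_*\lesssim\epsilon+\epsilon_1^{1/2}E .$$
Finally, $\Box\psi=\mathcal O(\bar\partial\partial\psi)$ by (3.1). So (3.7), (5.3) and elliptic regularity on $K$ give
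$$\big\|q^{-1/2}|\psi|_{N,2}\big\|_*\lesssim\epsilon+\epsilon_1^{1/2}E .$$

These estimates cover every term of $E$ except $\partial^{\le1}F$, which is explicit, and $\partial^{\le1}(\mathbf h\cdot\partial\mathbf h)$, which is covered by (5.3). Hence $E\lesssim\epsilon+\epsilon_1^{1/2}E$. Since $\mathcal D_T$ is compact, $E$ is finite, and so $E\lesssim\epsilon$.

Every point of $\mathcal D_T$ lies in a translate of $\mathcal D_2$ contained in $\mathcal D_T$. Sobolev's inequality there gives $|\phi|_{N-3}+|\mathbf b|_{N-3}\lesssim\epsilon\tau^8$. This implies Proposition A. ∎

## 6. Proof of Proposition B

**Lemma 6.1.** *Let $\rho\ge0$. Suppose that $|f|+\tau|\partial f|\le\tau^{-1-\nu}$ at $t=1$, and that on $\mathcal D_T$*
$$|\Box f|\le\tau^\rho\big(\tau^{-2-\delta}q^{-5/4}+\tau^{-3}1_{u\ge0}\big).$$
*Then $|f|\lesssim\tau^{\rho-1}q_-^{-\nu}$. If $\rho\ge\kappa$, one may replace $\tau^{-2-\delta}$ by $\tau^{-2}$ in the hypothesis.*

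*Proof.* Kirchhoff's formula bounds the free part by $C\tau^{-1}q^{-\nu}$. Let $M(u,v)$ be the given bound on the source, where $v=t+r\approx\tau$. The fundamental solution is positive, so the Duhamel part is at most
$$\frac Cr\int_{\max(1,|u|)}^{t+r}\int_{-v}^uv\,M(u',v)\,du'\,dv .$$
The inner integral is at most $Cv^\rho\big(v^{-1-\delta}q_-^{-1/4}+u_+v^{-2}\big)$.

If $r\le t/2$, the outer interval has length at most $2r$, and $v\approx t$ on it. If $r\ge t/2$, then $r\approx\tau$, and the integrals of $v^{-1-\delta}$ and $u_+v^{-2}$ over the interval are bounded. For the last assertion, use $\int_1^{t+r}v^{\rho-1}dv\lesssim\tau^\rho$. ∎

Assume $\mathrm B_{j+20}(Y\tau^\delta)$. Assign sizes as follows.

| Quantity | Size |
|---|---|
| $\partial^i\phi$, $0\le i\le2$ | $\tau^{-1+\delta}q^{-i}$ |
| $D^{\le2}\psi$ | $\tau^{-3/2}$ |
| $\bar\partial\phi$, $\ \mathbf h\cdot\partial\mathbf h$, $\ F$, $\ \lvert x\rvert\,\partial F$ | $\tau^{-2+2\delta}$ |
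| $\bar\partial\partial\phi$ | $\tau^{-2+2\delta}q^{-1}$ |
| $\hat H_{\ell\ell}$ | $\tau^{-1-\nu/2}q^{1/2}$ |

Each quantity is bounded by $CY\tau^\delta$ times its size in $|\cdot|_{j+18}$, and by $C\epsilon_1$ times its size in $|\cdot|_{\rm lo}$. By (4.3), a product is bounded by $CY\tau^\delta$ times the product of the sizes.

Put $\phi^1=\phi-\phi^0$. Expand $\hat H^{ab}\partial_a\partial_b\phi$ in (E2) using (3.1). This gives
$$\Box\phi^1=\ell\otimes\ell\,\bar{\mathcal P}(\pi\mathsf n\phi)+\mathcal M+\mathcal R, \tag{6.1}$$
where
$$\mathcal M=\mathcal O(D^{\le2}\psi\cdot D^{\le2}\psi)-\Box\big(\chi(r/t)\mathfrak m/r\big),$$
$$|\mathcal R|_{j+18}\lesssim Y\tau^{4\delta}\big(\tau^{-5/2}q^{-1}+\tau^{-2-\nu/2}q^{-3/2}\big)\lesssim Y\tau^{-2-\delta}q^{-5/4}.$$
The cutoff term in $\mathcal M$ is $O(\epsilon\tau^{-3})$ and is supported in $r\le t/2$. Similarly, (E3) and (3.7) give
$$|\mathcal K_\phi\psi|_{j+18}\lesssim Y\tau^{-2+3\delta}q^{-1},\qquad|(\Box-\mathcal L-\Pi)\psi|_{j+18}\lesssim Y\tau^{-2+3\delta}. \tag{6.2}$$

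Along every path used below, $\tau$ is at most its value at the point being estimated. So the paths stay in $\mathcal D_T$, and the nondecreasing factors $Y$ and $\tau^{\kappa[I]}$ can be taken out of the integrals.

### Step 1. The bound (B4)

The projection $\pi$ kills the first term of (6.1). It is homogeneous of degree $0$, so $\ell^a\partial_a\pi=0$. Then (3.1) gives $[\Box,\pi]\phi^1=\mathcal O(|x|^{-2}Z^{\le1}\phi^1)$.

For $f=\Gamma^I(\pi\phi^1)$ with $|I|\le j+16$, it follows that
$$|(\partial_t+\partial_r)(\partial_t-\partial_r)(rf)|=|r^{-1}\Delta_{S^2}f-r\Box f|\lesssim Y\tau^{\kappa[I]}\big(\tau^{-2+3\delta}+\tau^{-1-\delta}q^{-5/4}\big)$$
in the region $|u|\le t/2$. Integrate along outgoing null lines, starting from $|u|=t/2$ or from $t=1$. At the starting point $\tau\approx q$, and $|(\partial_t-\partial_r)(rf)|\lesssim Y\tau^{\kappa[I]}q^{-1+2\delta}$. We get
$$|(\partial_t-\partial_r)(rf)|\lesssim Y\tau^{\kappa[I]}q^{-3/4}.$$

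By (3.1), $|\partial f|\lesssim|(\partial_t-\partial_r)f|+\tau^{-1}|Zf|$. The terms $\tau^{-1}Z^{\le1}\phi^1$ and $\partial\phi^0$ are $O(Y\tau^{-2+3\delta})$, and so is $\partial\phi$ where $|u|\ge t/2$. Hence (B4) holds at order $j+16$ with constant $CY$.

### Step 2. The massive field near and outside the cone

Let $f=\Gamma^I\psi$ with $|I|\le j+18$. The field $\mathsf t=\partial_r-\frac12\partial_t$ is tangent to the level sets of $\tau$. Its integral curves are straight, and $\ell(\mathsf t)\approx1$. By (3.1) and (6.2),
$$\big\|\lambda\,\ell(\mathsf t)^{-2}\,\mathsf t^2f-(\mathcal L+\Pi)f\big\|\lesssim Y\tau^{\kappa[I]-2+3\delta}. \tag{6.3}$$

Consider an integral segment of $\mathsf t$ joining the cone $r=t$ to the surface $t=1$. On it $\lambda\ge0$. Take a point of the segment where $\|f\|$ is largest. There are three possibilities.

- At an interior point, $\langle\mathsf t^2f,f\rangle_0\le0$.
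- On the cone, $\lambda=0$.
- At $t=1$, $\|\mathsf t^2f\|\lesssim\epsilon\tau^{-3}$ by (2.5).

In each case, pairing (6.3) with $f$ bounds $\|f\|$ by the right side of (6.3). With (6.2) and elliptic regularity,
$$|D^{\le2}\psi|_{j+15}\lesssim Y\tau^{-2+3\delta}\qquad(u\le0). \tag{6.4}$$

For $0\le u\le t^{9/10}$ we have $|\lambda|\lesssim\tau^{-1/10}$. So (3.1) gives $|\Box\psi|_{j+18}\lesssim Y\tau^{-8/5+2\delta}$. Using (6.2) again,
$$|D^{\le2}\psi|_{j+15}\lesssim Y\tau^{-8/5+2\delta}\qquad(u\le t^{9/10}). \tag{6.5}$$

### Step 3. The bounds (B1) and (B3)

Put $j_1=j+8$. Let $\mathsf A$ and $\mathsf B$ be the least constants for which (B3) holds with $\mathsf AY$ and (B1) holds with $\mathsf BY$, both at order $j_1$. They are finite by compactness.

*The massless field.* By Step 1, (4.3) and (6.4),
$$|\bar{\mathcal P}(\pi\mathsf n\phi)|_{j_1}\lesssim Y\tau^{-2}q^{-3/2},$$
$$|\mathcal M+\mathcal R|_{j_1}\lesssim(1+\epsilon_1\mathsf A)Y\tau^{-3}1_{u\ge0}+Y\tau^{-2-\delta}q^{-5/4}.$$
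Apply Lemma 6.1 to $\Gamma^I\phi^1$ with $\rho=\sigma+\kappa\max([I],1)$. The term $\ell\otimes\ell\,\bar{\mathcal P}$ has no $\zeta$ components, so for those we may take $\rho=\sigma+\kappa[I]$. We obtain
$$\mathsf B\lesssim1+\epsilon_1\mathsf A,\qquad|\phi^1|_{j_1}\lesssim(1+\epsilon_1\mathsf A)Y\tau^{-1+\kappa}q_-^{-\nu}. \tag{6.6}$$

*The massive field.* By (6.5), it suffices to work in $\Omega=\{u\ge t^{9/10}\}$, where $\tau\approx t$. Let $f=\partial^\alpha\Gamma^I\psi$ with $|\alpha|\le2$ and $|I|\le j_1$.

The commutator $[\partial^\alpha\Gamma^I,\mathcal K_\phi]\psi$ is a sum of terms $c_JD^{\le2}\Gamma^{J'}\psi$ with $J\ne\emptyset$. Here $c_J$ is an iterated Lie derivative of a coefficient that depends only on $\phi$ and vanishes at $\phi=0$.

If $J$ contains a translation, the term contains $\partial\phi$ and has the extra decay $q^{-1}\lesssim t^{-9/10}$. Otherwise $J$ consists of $Z$'s. Since each $Z$ has order two, both $|J|$ and $|J'|$ are then at most $j_1$. One of the two factors is bounded by the bootstrap assumption, and the other by $\mathsf A$ or $\mathsf B$. With (6.2),
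$$\|\mathcal K_\phi f\|\lesssim Yt^{\kappa[I]}\big(t^{-2.8}+\epsilon_1(\mathsf A+\mathsf B)\,t^{-5/2}\,1_{[I]\ge1}\big). \tag{6.7}$$

Let $s^2=t^2-r^2$, so that $s^2\ge t^{1.9}$ in $\Omega$. Let $S=x^a\partial_a=s\partial_s$ and $\Delta_Z=\sum_iZ_{0i}^2-\sum_{i<i'}Z_{ii'}^2$. We use the identities
$$s^2\partial_a=-x_aS+x^bZ_{ab},\qquad(S+2)S=\Delta_Z-s^2\Box . \tag{6.8}$$
The first one gives
$$\partial_a\partial_bf=s^{-2}x_ax_b\,\partial_s^2f+O\big(t^3s^{-4}|Z\partial f|\big).$$

On a ray through the origin put $\Psi=t^{3/2}f$, $\gamma=s^{-2}\hat H^{ab}x_ax_b$ and $X=-s^{-1}x_aX^a$, and let a prime denote $\partial_s$. Then
$$(1-\gamma)\Psi''-2\nabla^z_X\Psi'+(\mathcal L_z+\Pi_z)\Psi=-t^{3/2}\mathcal K_\phi f+O_{L^2(K)}\big(Yt^{\kappa[I]-1.7}\big). \tag{6.9}$$
Indeed, every discarded term is at most
$$Ct^{3/2}\big(s^{-2}+|\phi|\,t^3s^{-4}\big)\sum_{|J|\le4}\|\Gamma^Jf\|_{H^1},$$
and the sum is $O(Yt^{\kappa[I]-3/2+2\delta})$ by hypothesis.

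Define
$$e=(1-\gamma)\langle\Psi',\Psi'\rangle_z+\langle(\mathcal L_z+\Pi_z)\Psi,\Psi\rangle_z\approx\|\Psi'\|^2+\|\Psi\|_{H^1}^2 .$$
For $\langle\cdot,\cdot\rangle_z$, the operator $\nabla^z_X$ is skew-adjoint and $\mathcal L_z+\Pi_z$ is self-adjoint. Therefore
$$|e'|\lesssim(|\gamma'|+|z'|)\,e+e^{1/2}\,\|\text{right side of (6.9)}\| .$$
Along the ray $ds\le dt$, and the bootstrap assumption gives $|d\gamma/dt|+|dz/dt|\lesssim\epsilon_1t^{-1.7}$.

The ray enters $\Omega$ at a point where $u=t^{9/10}$ and $t\ge1$. There (6.5) and $t/s\le t^{1/20}$ give $e^{1/2}\lesssim Yt^{\kappa[I]}$. Apply Gronwall's inequality, using $\int_1^tt'^{\,\kappa[I]-1}dt'\lesssim t^{\kappa[I]}$ for $[I]\ge1$. We obtain
$$|\partial^{\le2}\psi|_{j_1,1}\lesssim\big(1+\epsilon_1(\mathsf A+\mathsf B)\big)Y\tau^{-3/2}.$$
By (6.2), the same bound holds for $|\psi|_{j_1,2}$. Hence $\mathsf A\lesssim1+\epsilon_1(\mathsf A+\mathsf B)$. Together with (6.6), this gives $\mathsf A+\mathsf B\lesssim1$.

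### Step 4. The bound (B2)

We now know that $|\Box\phi^1|_{j_1}\lesssim Y\tau^{-2}q^{-1}q_-^{-\nu}$. The identities (6.8) hold on both sides of the cone, with $s^2=t^2-r^2$. For $f=\Gamma^I\phi^1$ with $|I|\le j+4$, they and (6.6) give
$$|(S+2)Sf|\lesssim Y\tau^{\kappa[I]-1+3\kappa}q_-^{-\nu}.$$
Integrate $\frac d{d\mu}\big(\mu^2(Sf)(\mu x)\big)$ from $\mu=1/t$ to $\mu=1$. Since $\tau(\mu x)=\mu\tau(x)$ and $q_-(\mu x)\ge\mu q_-(x)$, the function $Sf$ obeys the same bound.

By (6.8), $q|\partial f|\lesssim|Sf|+|Zf|+|\partial f|$. By (3.1), $q|\partial^2f|\lesssim\tau|\Box f|+|Z\partial f|+|\partial^2f|$. Hence
$$q|\partial\phi^1|_{j+4}\lesssim Y\tau^{-1+3\kappa}q_-^{-\nu},\qquad q^2|\partial^2\phi^1|_{j+2}\lesssim Y\tau^{-1+4\kappa}. \tag{6.10}$$
Since $4\kappa=\delta$, this proves (B2).

### Step 5. The bound (B5)

For $r\le t/2$ or $r\ge2t$ we have $q\approx\tau$, and (B5) follows from (B1).

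For $r\ge t/2$, the field $\phi^0$ solves (E5) with zero right side. Subtract, contract with $\ell^b$, and use (3.1), (6.6) and (6.10). With $\phi^1_{\ell\ell}=\phi^1_{ab}\ell^a\ell^b$, we get
$$|\partial\phi^1_{\ell\ell}|_j\lesssim|\bar\partial\phi^1|_j+\tau^{-1}|\phi^1|_j+Y\tau^{-2+3\delta}q^{-1/2}\lesssim Y\tau^{-2+3\delta}q_-^{-\nu}.$$
Integrate in $t$ from $t=1$ at fixed $\vec x$. Along this path $\tau\approx r$, so
$$|\phi^1_{\ell\ell}|_j\lesssim Y\tau^{-2+3\delta}(\tau^{1-\nu}+q).$$
For $t/2\le r\le2t$, formula (2.3) gives $|\phi^0_{\ell\ell}|_j\lesssim\epsilon q\tau^{-2}$. Finally, $\hat H_{\ell\ell}=-\phi_{\ell\ell}+\mathcal O(\phi\cdot\phi)$. This proves (B5) and Proposition B. ∎

## 7. Proofs of the theorems

### Global existence

Start from Proposition A and apply Proposition B $\lceil11/\delta\rceil$ times, each time lowering the exponent by $\delta$ until it reaches $0$. By (4.1), we obtain $\mathrm B_{N_0+m+2}(C\epsilon)$.

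It remains to recover regularity on $K$. For $l\le m$ and $i+l\le N_0+m$, elliptic regularity, (3.7) and (4.3) give
$$|\psi|_{i,l+2}\lesssim|\psi|_{i+2,l}+\epsilon_1\big(|\psi|_{i,l+2}+|\psi|_{i+1,l+1}\big)+\epsilon\tau^{-3/2}.$$
Induction on $l$ yields $|D^{\le2}\psi|_{N_0,m}\lesssim\epsilon\tau^{-3/2}$.

Thus the bootstrap assumption holds with $C\epsilon$ in place of $\epsilon_1$, where $C$ is independent of $T$. Take $\epsilon$ so small that $C\epsilon\le\epsilon_1/2$. The assumption holds on $\mathcal D_2$ by Cauchy stability, and it controls $h$ in $C^2$. Continuity in $T$ and the continuation criterion give the solution, with these bounds, on all of $\{t\ge1\}$.

### Completeness

Causal curves have bounded coordinate speed and $K$ is compact. So the level sets of $t$ are Cauchy surfaces, and $t\to\infty$ along every future-inextendible causal geodesic.

Let $\mathsf p$ be the affine tangent of such a geodesic. Put $\mathsf v=\mathsf p/\mathsf p^0$ and $\mathsf E=-g(\mathsf p,\partial_t)\approx\mathsf p^0$, and let a dot denote $d/dt$ along it. We have $\ell(\mathsf v)=-(u+r\dot u)/|x|$. Split $\partial_th$ into $\pi\partial_th$ and a multiple of $\ell\otimes\ell$. The geodesic equation and (B1)–(B4) give
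$$|\dot{\mathsf E}/\mathsf E|\lesssim|\partial_th(\mathsf v,\mathsf v)|\lesssim\epsilon t^{-1}+\epsilon t^{-3/4}q^{-9/8}|\dot u| .$$

Causality gives $\dot u\ge-Ct^{-1/2}$, so $|\dot u|\le\dot u+2Ct^{-1/2}$. The function $\langle u\rangle^{-9/8}$ has a bounded primitive, so an integration by parts shows that the last term is integrable in $t$. Hence $\mathsf E$ grows at most like $t^{C\epsilon}$, and the affine length $\int dt/\mathsf p^0$ is infinite. This proves Theorem 2. ∎

### Proof of Theorem 1

Define a tail by
$$\mathfrak m=(c+\operatorname{tr}\mathfrak z)\,dt^2+c\,\mathsf e+\mathfrak z .$$
At $t=1$, take zero shift and $g_{00}=-1+\chi(r)\mathfrak m_{00}/r$. We verify (2.5) with $C\epsilon$ in place of $\epsilon$. Only large $r$ needs attention, and there $F$ vanishes near $t=1$.

First compute the time derivatives at $t=1$ from $V=0$ and (2.4), with $p_0'$ and $p_1'$ omitted. A metric that is parallel along $K$ equals some $\hat g_\phi$ with $k_z$ parallel. For such a metric $\Upsilon$ and $\mathcal C(g)$ vanish. So (3.4) reduces to
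$$g^{ab}\partial_a\partial_bh=Q_g(\partial h,\partial h),$$
which preserves parallel tensors.

The field $\mathfrak m/r$ solves the linear wave equation and the linear gauge condition. Therefore $\partial_tg_{0\mu}=O(\epsilon r^{-2-\nu})$. By induction, each further derivative of $h-\mathfrak m/r$ gains a factor $r^{-1}$.

Restoring $p_0'$ and $p_1'$ changes each derivative in (2.5) by $O(\epsilon r^{-5N})$. So Theorem 2 applies, both to $(g_0,\Theta)$ and to the time-reversed data $(g_0,-\Theta)$.

The resulting development is globally hyperbolic and causally geodesically complete, hence maximal. The decay statements follow from (B1) and (B3), since $g_{AB}=(k_z)_{AB}+\psi_{AB}+O(|\zeta|^2)$. ∎
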